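\documentclass{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}

\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\CP{\mathbb{CP}}
\def\cP{\mathcal{P}}
\def\del{\partial}
\def\eps{\varepsilon}
\def\vol{\operatorname{vol}}
\def\ord{\operatorname{ord}}
\def\Ent{\operatorname{Ent}}

\begin{document}

\title[Negative CSCK metrics on rational surfaces]
{K\"ahler metrics of constant negative scalar curvature
on generic rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the blow-up of $\CP^2$ at $r\geq 10$ very general points.
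We show that a K\"ahler class of negative total scalar curvature on $X$
contains a constant scalar curvature K\"ahler metric, unless $X$ carries
a counterexample to the conjecture that its negative curves are
$(-1)$-curves. This conjecture turns out to be equivalent to the
existence of such metrics in all symplectic classes $\alpha$ with
$c_1\cdot\alpha<0$. Without assuming it, we obtain the metrics in two
cases: for all these classes when the blow-ups have equal size, right up
to the full packing, and for arbitrary sizes when
$-\sqrt{\alpha^2}<c_1\cdot\alpha<0$.
\end{abstract}

\maketitle

\section{Introduction}

Calabi's problem asks which K\"ahler classes contain a constant scalar
curvature K\"ahler (CSCK) metric or, more generally, an extremal one.
After the work of Chen and Cheng \cite{CC}, it is known that a uniform
version of K-stability is sufficient \cite{Li,BJ2,MW}. This condition
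involves all the divisors lying over the manifold, and it is seldom
possible to verify it in a given class.

For rational surfaces, existence has mostly been obtained by
perturbation. One can blow up points with small weights \cite{AP},
resolve orbifold ruled surfaces \cite{RS}, move the K\"ahler class
slightly \cite{LS}, or blow up the base locus of a Lefschetz pencil and
use a suitable class depending on a small parameter \cite{SD}.
Rollin and Tipler \cite{RT} start from an extremal toric surface and
describe its extremal deformations in terms of the fan.

The general deformation of a toric surface of Picard number $r+1\geq 3$
is a blow-up of the plane at $r$ general points. When $r\geq 10$ its
K\"ahler cone contains classes $\alpha$ with $c_1\cdot\alpha<0$. These
classes are not K\"ahler on any toric surface, so they are out of reach
of the method of \cite{RT}. The purpose of this paper is to treat them
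globally, with no small parameter.

The main tool is again deformation theory, but it is applied to the
curves which could destabilize the surface. Such a curve has to follow
the blown-up points when they move. We deduce that either its genus is
large or its singularities are mild. In both cases an adjoint class is
nef, and the Hodge index theorem gives the required inequality.

\subsection{A typical example}
Throughout the paper, $X=X_r$ is the blow-up of $\CP^2$ at $r\geq 10$
generic points (cf. \S\ref{sec:weyl}; a very general configuration is
generic). We write $H$ for the class of a line, $E_1,\dots,E_r$ for the
exceptional curves and $K=-3H+\sum E_i$ for the canonical class.

Give all the blow-ups the same size, so that
$$
\alpha=aH-b(E_1+\dots+E_r),\qquad a,b>0.
$$
The volume is positive when $a>b\sqrt r$, and the total scalar curvature
is negative when $a<rb/3$. We show that no further condition is needed.

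\begin{theorem}\label{thm:equal}
For every $r\geq 10$ and all real numbers $a,b>0$ such that
$$
\sqrt r<\frac ab<\frac r3,
$$
the class $aH-b\sum E_i$ on $X_r$ contains a K\"ahler metric of constant
negative scalar curvature.
\end{theorem}

The lower bound corresponds to a full packing of $\CP^2$ by $r$ equal
symplectic balls \cite{Bi}. That these classes are K\"ahler at all is
the content of Nagata's conjecture, proved by Nagata when $r$ is a square
\cite{Na} and recently by OpenAI in general \cite{OA} (see also
\cite{Te,It}). We use this result in the proof of
Theorem~\ref{thm:equal}, and in none of the other theorems.

\subsection{General results}
By a curve we mean a reduced irreducible one. It is \emph{negative} if
its self-intersection is negative. Consider the cone
$$
\cP=\{\alpha\in H^2(X,\R)\mid \alpha^2>0,\ \alpha\cdot H>0,\
\alpha\cdot E>0\text{ for all $(-1)$-curves }E\}.
$$
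It contains the K\"ahler cone. By \cite{LL}, it is the set of classes of
symplectic forms with canonical class $K$. We put
$\cP^-=\{\alpha\in\cP\mid K\cdot\alpha>0\}$.

Our general criterion involves the negative curves only.

\begin{theorem}\label{thm:main}
Let $\alpha\in\cP^-$ be a K\"ahler class on $X$. Suppose that every
negative curve $C\subset X$ satisfies
\begin{equation}\label{eq:slope}
\frac{K\cdot C}{\alpha\cdot C}\leq\frac{K\cdot\alpha}{\alpha^2}.
\end{equation}
Then $\alpha$ contains a CSCK metric.
\end{theorem}

Inequality \eqref{eq:slope} is obvious for $(-1)$-curves. The
\emph{negative curves conjecture}, a consequence of the
Segre--Harbourne--Gimigliano--Hirschowitz conjecture on plane curves,
predicts that $X$ has no other negative curve (cf. \cite{dF}). It is
still open. It can now be restated as a solution of Calabi's problem.

\begin{theorem}\label{thm:equiv}
For each $r\geq 10$, the following are equivalent:
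\begin{enumerate}
\item every negative curve on $X_r$ is a $(-1)$-curve;
\item every class of $\cP^-$ contains a CSCK metric on $X_r$.
\end{enumerate}
\end{theorem}

We also obtain enough control on possible counterexamples to the
conjecture to dispense with it in some cases. Theorem~\ref{thm:equal} is
one of them. Another is an explicit open cone, defined by an inequality
which does not depend on $r$.

\begin{theorem}\label{thm:small}
Every class $\alpha\in\cP$ with $0<K\cdot\alpha<\sqrt{\alpha^2}$ contains
a CSCK metric.
\end{theorem}

On a rational $4$-manifold the symplectic canonical class is unique up
to diffeomorphism, and cohomologous symplectic forms are diffeomorphic
\cite{Mc,LL}. Hence the three theorems above on $\cP^-$ have the
following consequence.

\begin{corollary}
Let $\omega$ be a symplectic form on $\CP^2\#r\overline{\CP}{}^2$ with
$c_1\cdot[\omega]<0$. Then $\omega$ is the K\"ahler form of a CSCK metric
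in each of the following cases:
\begin{enumerate}
\item it is obtained from $\CP^2$ by blowing up balls of equal size;
\item $(c_1\cdot[\omega])^2<[\omega]^2$;
\item the negative curves conjecture holds for $r$ points.
\end{enumerate}
\end{corollary}

\begin{remark}
On surfaces with ample canonical class, it is known that instability is
tied to negative curves. This comes from the $J$-equation \cite{Ch,SW},
where the Hodge index theorem enters through inequality \eqref{eq:hodge}
below. Conversely, Panov and Ross \cite{PR} showed that negative curves
of high genus do destabilize. On $X$ the canonical class is not even
pseudoeffective. The new point is to replace it, for each curve
separately, by a nef class whose cost is paid by the entropy.
\end{remark}

\begin{remark}
We do not prove the negative curves conjecture, so existence on the whole
of $\cP^-$ remains conditional. By Theorem~\ref{thm:equiv}, this
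hypothesis cannot be weakened. Classes with $c_1\cdot\alpha\geq 0$ are not
considered here.
\end{remark}

\subsection{Plan of the paper}
In Section~\ref{sec:stab} we reduce the existence of CSCK metrics on a
surface to an inequality for nef classes. Section~\ref{sec:curves} studies
the curves of $X$ and proves Theorem~\ref{thm:main} in a sharper form.
The other theorems are deduced in Section~\ref{sec:appl}.

\section{Stability of polarized surfaces}\label{sec:stab}

In this section only, $X$ is any smooth projective surface and $\alpha$ is
an ample real class with $K\cdot\alpha>0$. After scaling we may suppose
that $\alpha$ is \emph{normalized}, that is
$$
K\cdot\alpha=\alpha^2=:V.
$$
A \emph{model} is a birational morphism $\pi:Y\to X$ from a smooth
projective surface. Pull-backs of classes are left implicit. The log
discrepancy of a prime divisor $E\subset Y$ is
$A(E)=1+\ord_E(K_{Y/X})$.

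If $B,B',P$ lie in the closure of the positive cone of $Y$, for instance
if they are nef, the Hodge index theorem gives
\begin{equation}\label{eq:hodge}
B\cdot B'\geq\sqrt{B^2B'^2},\qquad
(B\cdot B')P^2\leq 2(B\cdot P)(B'\cdot P).
\end{equation}
For the second inequality, split $B$ and $B'$ along
$\R P\oplus P^\perp$ and apply the Cauchy--Schwarz inequality in $P^\perp$.

\subsection{The valuative criterion}
A \emph{divisorial measure} is a probability measure
$\xi=\sum\xi_i\delta_{v_i}$, with $\xi_i>0$, supported on finitely many
distinct valuations $v_i=c_i\ord_{F_i}$ ($1\leq i\leq k$) and possibly on
the trivial valuation $v_0$. Here $c_i\in\Q_{>0}$, and the $F_i$ are prime
divisors on a model $Y$. One sets $A(v_i)=c_iA(F_i)$ and $A(v_0)=0$.

Attach a real number $t_i$ to each $v_i$, with $t_0=+\infty$ if $v_0$ does
not occur. Choose $s_0<\min t_i$ and put
$$
G_s=\sum_{F}\ \max_{F_i=F}\frac{(s-t_i)_+}{c_i}\,F,\qquad
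S_\alpha(t)=s_0+\frac1{\alpha^2}\int_{s_0}^{t_0}\vol(\alpha-G_s)\,ds .
$$
The energy and the $\beta$-invariant of $\xi$, introduced by Boucksom and
Jonsson \cite{BJ2}, are given by
\begin{equation}\label{eq:beta}
\|\xi\|_\alpha=\max_t\Big(S_\alpha(t)-\sum\xi_it_i\Big),\qquad
\beta(\xi)=\sum\xi_iA(v_i)
+\frac{d}{d\tau}\Big|_{\tau=0}\|\xi\|_{\alpha+\tau K}.
\end{equation}
The derivative exists by \cite{BJ2}. For this expression of the energy,
see \cite[Proposition 4.7]{BJ3} and \cite[\S10.1]{MW}. We shall use the
following theorem. It is due to Li \cite{Li} and Boucksom--Jonsson
\cite{BJ2} for rational classes, and to Mesquita-Piccione and Witt
Nystr\"om \cite{MW} in general.

\begin{theorem}\label{thm:ytd}
If there is $\sigma>0$ such that $\beta(\xi)\geq\sigma\|\xi\|_\alpha$ for
every divisorial measure $\xi$, then $\alpha$ contains a CSCK metric.
\end{theorem}

\subsection{Reduction to an inequality for nef classes}

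\begin{definition}
A \emph{decomposition} of $\alpha$ is an identity $\alpha=P+N$ on some
model $Y$, where $P$ is a nef class with $P^2>0$ and $N$ is an effective
$\R$-divisor. We put
$$
\Ent=\sum_{E\subset\operatorname{supp}N}A(E)\,P\cdot E,
\qquad e=K\cdot P+\Ent .
$$
\end{definition}

These numbers do not change when $P$ and $N$ are pulled back to a higher
model. Note that $P^2\leq\alpha\cdot P\leq V$. The next formula is in the
spirit of the one of Dervan and Legendre \cite{DL} for a single valuation.

\begin{lemma}\label{lem:formula}
For every divisorial measure $\xi$ there is a family of decompositions
$\alpha=P_s+N_s$, $s\in[s_0,s_1)$, such that $P_{s_0}=\alpha$, the function
$\sqrt{P_s^2}$ is continuous, concave and nonincreasing, and
$$
\beta(\xi)=\frac2V\int_{s_0}^{s_1}(e_s-P_s^2)\,ds,\qquad
\|\xi\|_\alpha=\frac2V\int_{s_0}^{s_1}P_s\cdot N_s\,ds .
$$
\end{lemma}

\begin{proof}
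Let $t$ achieve the maximum in \eqref{eq:beta}. The coefficients of $G_s$
are convex and nondecreasing, and they vanish at $s_0$. Hence
$\alpha-G_s$ is big below some threshold and is not pseudoeffective above
it. Let $s_1$ be the minimum of this threshold and $t_0$. Let $P_s$ be the
positive part of the Zariski decomposition of $\alpha-G_s$, and let $N_s$
be the sum of $G_s$ and the negative part. The concavity of
$\sqrt{P_s^2}$ follows from that of $\sqrt{\vol}$.

The volume is locally Lipschitz, and its differential at $\alpha-G_s$ is
$2P_s$. We may therefore differentiate $S_\alpha(t)$ under the integral
sign. Since $t$ is a maximum, we get for $i\geq 1$
$$
\xi_i=\frac{\del S_\alpha}{\del t_i}=\frac{2}{Vc_i}\int_{I_i}P_s\cdot F_i\,ds,
$$
where $I_i$ is the set of $s\in(t_i,s_1)$ for which $(s-t_i)/c_i$ is the
coefficient of $F_i$ in $G_s$. As $P_s$ is orthogonal to the components of
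the negative part, it follows that
$$
\sum\xi_iA(v_i)=\frac2V\int_{s_0}^{s_1}\Ent_s\,ds .
$$
For any class $\gamma$ we have
$\|\xi\|_{\alpha+\tau\gamma}\geq S_{\alpha+\tau\gamma}(t)-\sum\xi_it_i$, with
equality at $\tau=0$. Thus the two sides have the same derivative there,
namely
$$
\frac2V\int_{s_0}^{s_1}\Big(\gamma\cdot P_s
-\frac{\alpha\cdot\gamma}{V}P_s^2\Big)ds .
$$
The choice $\gamma=K$ gives the first formula. The choice $\gamma=\alpha$
gives the second, because $\|\xi\|_\alpha$ is homogeneous of degree one in
$\alpha$.
\end{proof}

\begin{proposition}\label{prop:reduction}
Suppose that for each $\eps>0$ there is $\delta>0$ with the following
property: if $\alpha=P+N$ is a decomposition with $e\leq(1+\delta)P^2$,
then each component $C$ of $\pi_*N$ satisfies
\begin{equation}\label{eq:key}
K\cdot C\leq(1+\eps)\,\alpha\cdot C+P\cdot C .
\end{equation}
Then $\alpha$ contains a CSCK metric.
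\end{proposition}

\begin{proof}
Put $\bar P=\pi_*P$ and $\bar N=\pi_*N$. Since $P^2\leq\bar P^2$ and
$K\cdot\alpha=\alpha^2$,
$$
e-P^2\geq\Ent+K\cdot\bar P-\bar P^2=\Ent+(\alpha+\bar P-K)\cdot\bar N .
$$
By the hypothesis,
\begin{equation}\label{eq:impl}
e\leq(1+\delta)P^2\quad\Longrightarrow\quad
e-P^2\geq\Ent-\eps\,\alpha\cdot N .
\end{equation}
If $e\leq P^2$ this applies for every $\eps$. Hence $e\geq P^2$ for all
decompositions.

We now make this inequality uniform. Let $L$ be very ample with $L-\alpha$
ample, and let $x$ be the coefficient of a divisor $E$ in $N$. Then $L-xE$
is big, so there is an effective $\Q$-divisor $D\equiv L$ with
$\ord_ED\geq x$. The multiplicities of $D$ are at most $L^2$, whence
$x\leq L^2A(E)$. Therefore
$$
\Ent\geq c\,P\cdot N,\qquad c=1/L^2 .
$$
Put $f=\sqrt{P^2/V}$. By \eqref{eq:hodge} we have $\alpha\cdot P\geq Vf$, so
$$
Vf(1-f)\leq P\cdot N\leq V,\qquad \alpha\cdot N\leq V(1-f).
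$$
Suppose that $f\geq 1/2$, so that $\alpha\cdot N\leq 2P\cdot N$. Take
$\eps=c/4$ and the corresponding $\delta$. Either \eqref{eq:impl} gives
$e-P^2\geq\frac c2P\cdot N$, or
$e-P^2>\delta P^2\geq\frac\delta4P\cdot N$. In both cases
$$
e-P^2\geq\sigma_0\,P\cdot N,\qquad\sigma_0=\min(c/2,\delta/4).
$$

Consider finally the family of Lemma~\ref{lem:formula}. If $f(s)\geq1/2$
for all $s$, we get $\beta(\xi)\geq\sigma_0\|\xi\|_\alpha$. Otherwise there
are $s'<s''$ with $f(s')=3/4$ and $f(s'')=1/2$. By concavity,
$s_1-s''\leq2(s''-s')$. As $P_s\cdot N_s\geq 3V/16$ on $[s',s'']$,
$$
\int_{s''}^{s_1}P_s\cdot N_s\,ds\leq 11\int_{s'}^{s''}P_s\cdot N_s\,ds .
$$
So $\beta(\xi)\geq\frac{\sigma_0}{12}\|\xi\|_\alpha$ in all cases, and
Theorem~\ref{thm:ytd} applies.
\end{proof}

\section{Curves on generic rational surfaces}\label{sec:curves}

Inequality \eqref{eq:key} is obvious when $K\cdot C\leq 0$. We return to
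$X=X_r$ and study the curves with $K\cdot C>0$.

\subsection{Action of the Weyl group}\label{sec:weyl}
The points $p_1,\dots,p_r$ are \emph{generic} if, after $p_1,\dots,p_4$ are
sent to the standard projective frame, the affine coordinates of the
other points are algebraically independent over $\Q$. All generic
configurations are conjugate under $\operatorname{Aut}(\C)$, so they share the
numerical properties of very general ones. We write $X_l$ for the blow-up
of the first $l$ points, and $K_l$ for its canonical class.

The Weyl group $W$ is generated by the reflections
$y\mapsto y+(y\cdot\gamma)\gamma$ in the simple roots
$\gamma=H-E_1-E_2-E_3$ and $\gamma=E_i-E_{i+1}$. A class is
\emph{dominant} if it is nonnegative on the simple roots. We use three
known facts.
\begin{itemize}
\item For each $w\in W$, the basis $(wH,wE_1,\dots,wE_r)$ comes from another
\emph{presentation} of $X$ as a blow-up of $\CP^2$. Its centers are again
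generic, since $W$ acts on the space of configurations by birational maps
defined over $\Q$. The $(-1)$-curves form the orbit of $E_r$
(cf. \cite{Na2,DO}).
\item If $y$ is dominant then, as for any Coxeter group, $wy-y$ is a
nonnegative combination of simple roots. Hence
\begin{equation}\label{eq:dom}
x\cdot wy\geq x\cdot y\qquad\text{for dominant }x,y\text{ and }w\in W .
\end{equation}
\item A negative curve of geometric genus $0$ on $X$ is a $(-1)$-curve
(de Fernex \cite{dF}). By adjunction, every other negative curve has
$K\cdot C>0$.
\end{itemize}

Let $C$ be a curve with $K\cdot C>0$. Choose a presentation in which its
degree is minimal, and order the points so that
$$
C=dH-\sum_{i=1}^nm_iE_i,\qquad m_1\geq\dots\geq m_n>0 .
$$
We call this presentation \emph{standard}. The class $C$ is then dominant,
that is $d\geq m_1+m_2+m_3$. As $\sum m_i>3d$, this forces $n\geq10$.

We denote the two smallest multiplicities by
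$$
\mu=m_n\leq\nu=m_{n-1}.
$$
Let $g$ be the geometric genus of $C$, let $\delta_C=p_a(C)-g$, and let
$M$ be the largest multiplicity of a point of the curve $C\subset X$.
Then $2\delta_C\geq M(M-1)$. We also put
\begin{equation}\label{eq:ell}
\ell=2g-2-K\cdot C+\mu=C^2-2\delta_C+\mu .
\end{equation}

\subsection{Deformations of a curve}
Part (1) of the next proposition is a form of Xu's lemma \cite{Xu}, which
builds on \cite{EL} and was refined in \cite{Ba,KSS}. It is proved by
moving one of the points. For part (2) we move two points, and use the
extra freedom to keep a singular point of $C$ and a tangent direction
fixed.

\begin{proposition}\label{prop:deform}
Let $C\subset X$ be a curve with $K\cdot C>0$.
\begin{enumerate}
\item We have $\ell\geq0$. If $\mu\geq2$ and $g\geq1$, then $\ell\geq2$.
\item If $K\cdot C>2g-2$, then $\nu\geq2$ and the pair $(X,\frac1\nu C)$ is
log canonical.
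\end{enumerate}
\end{proposition}

\begin{proof}
Let $k_0\subset\C$ be the algebraic closure of the field generated by the
coordinates of $p_1,\dots,p_{n-2}$. The surface $Z=X_{n-2}$ is defined over
$k_0$. Complete the four coordinates of $p_{n-1}$ and $p_n$ to a
transcendence basis of $\C$ over $k_0$. The corresponding four partial
derivatives span a complex vector space of $k_0$-derivations $\del$ of $\C$.
Applying $\del$ to the coordinates of a point $q\in Z$ gives a vector
$\del q\in T_qZ$, which is linear in $\del$. The pair
$(\del p_{n-1},\del p_n)$ is arbitrary and determines $\del$.

Let $h:\Gamma\to Z$ be the normalization of the image of $C$, and put
$$
\mathcal L=K_\Gamma\otimes h^*K_Z^{-1},\qquad\deg\mathcal L=\ell+\nu .
$$
Extend $\del$ to a derivation $D$ of $\C(\Gamma)$. In local coordinates
$(x,y)$ of $Z$ defined over $k_0$, set
$$
\sigma_\del=(Dy\,dx-Dx\,dy)\otimes(dx\wedge dy)^{-1}.
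$$
Two extensions differ by a rational vector field of $\Gamma$, so
$\sigma_\del$ does not depend on $D$. By the chain rule it does not depend
on the coordinates. If $z$ is a local parameter on $\Gamma$, we may choose
$Dz=0$, and then $D$ acts on power series in $z$ by applying $\del$ to the
coefficients. In particular $D$ does not lower orders of vanishing. We
obtain a linear map $\del\mapsto\sigma_\del\in H^0(\Gamma,\mathcal L)$.

\emph{The kernel.} Let $\Phi$ be the affine equation of the plane image of
$C$, with one coefficient equal to $1$. On $\Gamma$ we have
$$
\del\Phi+\Phi_xDx+\Phi_yDy=0,\qquad \Phi_x\,dx+\Phi_y\,dy=0 .
$$
If $\sigma_\del=0$, then $\del\Phi$ vanishes on the curve, so $\del\Phi=0$.
The singular points of the plane curve are algebraic over the
coefficients of $\Phi$. Hence $\del p_i=0$ if $m_i\geq2$. If $m_i=1$, then
$\del p_i$ is tangent to the curve. For each $i\in\{n-1,n\}$ with $m_i=1$,
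let us require $\del p_i$ to lie in a fixed line transverse to the curve.
This defines a space $U$ of derivations on which
$\del\mapsto\sigma_\del$ is injective. Its dimension is $4$ if $\mu\geq2$, $3$
if $\mu=1<\nu$, and $2$ if $\nu=1$.

\emph{The zeros.} Let $q\in Z$, and let $q'$ be a point in the first
infinitesimal neighborhood of $q$, of slope $c$ in the coordinates
$(x,y)$. Suppose that $\del q=0$ and $\del c=0$. The expression of
$\sigma_\del$ is then unchanged if we center the coordinates at $q$ and
replace $y$ by $y-cx$. Take a branch of the curve through $q$, with
multiplicities $n_1\geq1$ at $q$ and $n_2\geq0$ at $q'$. Along it
$\ord x\geq n_1$ and $\ord y\geq n_1+n_2$, so
\begin{equation}\label{eq:zeros}
\ord\sigma_\del\geq\ord x+\ord y-1\geq n_1+n_2 .
\end{equation}
If we only assume $\del q=0$, the same computation gives
$\ord\sigma_\del\geq n_1$.

We prove (1). The sections $\sigma_\del$ with $\del\in U$ and
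$\del p_{n-1}=0$ vanish on a fixed divisor of degree $\nu$. So a line bundle
of degree $\ell$ on $\Gamma$ has a nonzero section, and two independent
ones if $\mu\geq2$. This gives both assertions.

We prove (2). The hypothesis means that $\ell<\mu$. If $\nu=1$, then
$\ell=0$ and $K\cdot C=2g-1$, so $g\geq1$. But $\mathcal L$ would have
degree $1$ and two independent sections, which is impossible. Thus
$\nu\geq2$.

Recall that a boundary of multiplicity at most $1$ at a smooth point of a
surface is log canonical there. Suppose that $(X,\frac1\nu C)$ is not log
canonical at $q$, and let $M_1$ be the multiplicity of $C$ at $q$. Then
$M_1>\nu$. In particular $q\notin E_{n-1}\cup E_n$, and we can regard $q$ as
a point of $Z$. Blow up $q$. The exceptional curve has coefficient
$M_1/\nu-1$ in the crepant boundary, and the new pair is not log canonical
at some point $q'$ of this curve. The multiplicity $M_2$ of $C$ at $q'$
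therefore satisfies
$$
M_1+M_2>2\nu .
$$
If $\mu=1$, then $\ell=0$ and $\dim U=3$. Some nonzero $\del\in U$ has
$\del q=0$, so $M_1\leq\deg\mathcal L=\nu$, a contradiction. If $\mu\geq2$,
then $\dim U=4$ and some nonzero $\del\in U$ has $\del q=0$ and $\del c=0$.
By \eqref{eq:zeros}, $M_1+M_2\leq\ell+\nu<2\nu$, again a contradiction.
\end{proof}

\subsection{Adjoint classes}
Suppose that $K\cdot C>\max(0,2g-2)$, and put
$$
\lambda_C=\max\Big(\frac1\nu,\frac1M\Big).
$$
By Proposition~\ref{prop:deform}, the pair $(X,\lambda_CC)$ is log canonical.
For $\frac1\nu\leq\lambda\leq\lambda_C$, define in the standard presentation
\begin{equation}\label{eq:R}
R_\lambda=(\lambda d-3)H-\sum_{i=1}^n(\lambda m_i-1)_+E_i
=K+\lambda C-(1-\lambda\mu)_+E_n-\sum_{i>n}E_i .
\end{equation}
We have
\begin{equation}\label{eq:RC}
R_\lambda\cdot C=K\cdot C+\lambda C^2-\mu(1-\lambda\mu)_+ .
\end{equation}

\begin{lemma}\label{lem:nef}
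If $R_\lambda\cdot C\geq0$, then $R_\lambda$ is nef.
\end{lemma}

\begin{proof}
Put $l=n$ if $\lambda\mu\geq1$, and $l=n-1$ otherwise. Let $C_l$ be the image
of $C$ in $X_l$. Then $R_\lambda$ is the pull-back of $K_l+\lambda C_l$. The
pair $(X_l,\lambda C_l)$ is log canonical: if $l=n-1$, the boundary has
multiplicity $\lambda\mu<1$ at $p_n$.

If $R_\lambda$ is not nef, the cone theorem gives an extremal ray of $X_l$
spanned by a curve $B$ with $R_\lambda\cdot B<0$. By hypothesis
$B\neq C_l$, so $K_l\cdot B<0$ and $B$ is a $(-1)$-curve. The classes $C_l$
and $E_l$ are dominant on $X_l$. Hence \eqref{eq:dom} gives
$C_l\cdot B\geq m_l$, and $R_\lambda\cdot B\geq\lambda m_l-1\geq0$. This is a
contradiction.
\end{proof}

\begin{proposition}\label{prop:adjoint}
Let $C$ be a curve with $K\cdot C>0$. There is a nef class $R_C$ on a model
of $X$ with the following properties.
\begin{enumerate}
\item If $\alpha=P+N$ is a decomposition of an ample class and $C$ is a
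component of $\pi_*N$, then $R_C\cdot P\leq e$.
\item If $C^2\geq0$, then $R_C\cdot C\geq K\cdot C$.
\item If $C^2<0$, then $R_C=R_{\lambda_C}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $K\cdot C\leq2g-2$. Then $g\geq2$, and $C^2\geq0$ by
adjunction. Take a model $Y$ on which the strict transform $\tilde C$ is
smooth. As $H^1(Y,K_Y)=0$, the system $|K_Y+\tilde C|$ cuts out the complete
canonical system of $\tilde C$, so it has no base point on $\tilde C$. Let
$R_C$ be its moving part. This class is nef, and
$$
R_C\cdot C\geq R_C\cdot\tilde C=2g-2\geq K\cdot C .
$$
To check (1), we may suppose that the decomposition lives on a model $Y'$
above $Y$, where $K_{Y'}+\tilde C-R_C$ is still effective. A
$\pi$-exceptional curve $E$ outside the support of $N$ has
$P\cdot E=-N\cdot E\leq0$, so $P\cdot E=0$. It follows that
$$
e\geq(K_{Y'}+\tilde C)\cdot P\geq R_C\cdot P .
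$$

Suppose now that $K\cdot C>2g-2$. Put $\lambda=\lambda_C$ and
$R_C=R_\lambda$. By the negativity lemma $N\geq\pi^*\pi_*N$, so the support
of $N$ contains that of $\pi^*C$. Log canonicity means that
$A(E)\geq\lambda\ord_EC$ for all $E$. Therefore $\Ent\geq\lambda\,C\cdot P$,
and (1) follows from \eqref{eq:R}.

It remains to estimate \eqref{eq:RC} and apply Lemma~\ref{lem:nef}. Since
$\ell\geq0$,
\begin{equation}\label{eq:M}
M(M-1)\leq C^2+\mu .
\end{equation}
If $C^2<0$, this gives $M\leq\mu$, so $\lambda\mu\geq1$. Then
$R_C\cdot C\geq K\cdot C+C^2\geq0$, because $g\geq1$.

If $C^2\geq0$ and $\lambda\mu\geq1$, then (2) is clear. If $C^2\geq0$ and
$\lambda\mu<1$, then $\mu\leq M-1$, and \eqref{eq:M} gives $C^2\geq(M-1)^2$. As
$\lambda\geq1/M$,
$$
\lambda C^2-\mu(1-\lambda\mu)\geq\frac{(M-1)^2-\mu(M-\mu)}{M}\geq0 .
$$
This proves (2), and $R_C$ is nef in all cases.
\end{proof}

For a possible counterexample to the negative curves conjecture, we shall
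need more information.

\begin{lemma}\label{lem:negative}
Let $C$ be a negative curve which is not a $(-1)$-curve. Then
$\lambda_C=1/M$, $R_C^2\geq1$, and one of the following holds:
\begin{enumerate}
\item $\mu\geq3$, $C^2>-\mu$ and $\lambda_C\mu\geq5/2$;
\item $\mu=1$, $\nu\geq2$, $C^2=-1$ and $C$ is smooth of genus $g\geq2$.
\end{enumerate}
In both cases $R_C=K+\lambda_CC-\sum_{i>n}E_i$.
\end{lemma}

\begin{proof}
We know that $g\geq1$, $K\cdot C>2g-2$ and $M\leq\mu$. Hence
$\lambda:=\lambda_C=1/M$ and $\lambda\mu\geq1$, which gives the last formula.

Suppose that $\mu\geq2$. Then $\ell\geq2$, so
$$
1\leq|C^2|\leq\mu-2-M(M-1).
$$
Thus $\lambda\mu\geq M-1+3/M\geq5/2$, and (1) holds. The class
$R_{1/\mu}=K_n+C/\mu$ has $R_{1/\mu}\cdot C\geq K\cdot C+C^2\geq0$, so it is
nef by Lemma~\ref{lem:nef}. From $R_{1/\mu}^2\geq0$ we get
$2K\cdot C\geq(n-9)\mu$. Therefore
\begin{align*}
R_C^2&=9-n+2\lambda K\cdot C-\lambda^2|C^2|\\
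&\geq\lambda\mu-1-\lambda^2|C^2|
\ \geq\ \lambda\mu(1-\lambda)+2\lambda^2-\lambda .
\end{align*}
The last expression equals $1$ if $M=1$. It is at least $5/4$ if $M=2$, and
at least $2-1/8$ if $M\geq3$.

Suppose that $\mu=1$. Then $\ell=0$, so $C$ is smooth and $C^2=-1$. We have
$\nu\geq2$ by Proposition~\ref{prop:deform}. The image $C'$ of $C$ in
$X_{n-1}$ satisfies $C'^2=0$ and $K_{n-1}\cdot C'=2g-2$. The class
$R_{1/\nu}=K_{n-1}+C'/\nu$ has degree $2g-2$ on $C$, so it is nef. Hence
$$
10-n+\frac{4g-4}{\nu}\geq0,\qquad R_C^2=10-n+4g-4\geq2g-2 .
$$
If $g=1$, then $n=10$, and $C'=-\nu K_9$ by the Hodge index theorem. But on
the generic surface $X_9$, the only member of $|-\nu K_9|$ is $\nu$ times the
cubic through the nine points. This is impossible since $\nu\geq2$. So
$g\geq2$ and $R_C^2\geq2$.
\end{proof}

\subsection{Existence of CSCK metrics}

\begin{definition}
Let $\alpha\in\cP^-$ be a normalized K\"ahler class and let $\delta>0$. A
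negative curve $C$ with $K\cdot C>0$ is \emph{$\delta$-active} if some
decomposition $\alpha=P+N$ satisfies $R_C\cdot P\leq(1+\delta)P^2$.
\end{definition}

\begin{theorem}\label{thm:sharp}
Let $\alpha\in\cP^-$ be a normalized K\"ahler class. Suppose that for each
$\eps>0$ there is $\delta>0$ such that all $\delta$-active curves satisfy
$K\cdot C\leq(1+\eps)\,\alpha\cdot C$. Then $\alpha$ contains a CSCK metric.
\end{theorem}

\begin{proof}
We verify the hypothesis of Proposition~\ref{prop:reduction}, taking
$\delta\leq\eps/2$. Let $\alpha=P+N$ be a decomposition with
$e\leq(1+\delta)P^2$, and let $C$ be a component of $\pi_*N$. We may suppose
that $K\cdot C>0$. By Proposition~\ref{prop:adjoint},
$$
R_C\cdot P\leq(1+\delta)P^2 .
$$
If $C^2<0$, then $C$ is $\delta$-active and \eqref{eq:key} holds by
assumption. If $C^2\geq0$, then $C$ is nef, and \eqref{eq:hodge} gives
$$
K\cdot C\leq R_C\cdot C\leq\frac{2(R_C\cdot P)(P\cdot C)}{P^2}
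\leq2(1+\delta)\,P\cdot C .
$$
As $C$ is nef and $N$ is effective, $P\cdot C\leq\alpha\cdot C$. So
\eqref{eq:key} holds in this case too.
\end{proof}

For a normalized class, \eqref{eq:slope} reads $K\cdot C\leq\alpha\cdot C$.
Hence Theorem~\ref{thm:main} is a special case of Theorem~\ref{thm:sharp}.

\section{Applications}\label{sec:appl}

A class of $\cP$ is positive on every curve with $C^2\geq0$, by the Hodge
index theorem. By the Nakai--Moishezon criterion for real classes
\cite{CP}, it is K\"ahler as soon as it is positive on the negative curves
which are not $(-1)$-curves.

\subsection{The negative curves conjecture}

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
If (1) holds, all the classes of $\cP^-$ are K\"ahler, and
Theorem~\ref{thm:main} gives (2).

Conversely, let $C$ be a negative curve which is not a $(-1)$-curve. For
a nef class $B$, put
$$
B^*=B+\frac{B\cdot C}{|C^2|}\,C .
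$$
This class is orthogonal to $C$, and its degree on any other curve is at
least that of $B$. In the standard presentation, $R_C^*$ is also orthogonal
to the $E_i$ with $i>n$. By Lemma~\ref{lem:negative},
$$
K\cdot R_C^*=R_C\cdot R_C^*=(R_C^*)^2\geq R_C^2\geq1 .
$$
So if $B$ is a small ample class, then $R_C^*+B^*\in\cP^-$. This class is
orthogonal to $C$, so it contains no K\"ahler metric, and (2) fails.
\end{proof}

\subsection{Classes of small total scalar curvature}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Once $\alpha$ is normalized, the hypothesis becomes $V<1$. Let $C$ be a
negative curve which is not a $(-1)$-curve. By
Lemma~\ref{lem:negative} and \eqref{eq:hodge},
$$
V+\lambda_C\,\alpha\cdot C\geq R_C\cdot\alpha\geq\sqrt V>V .
$$
Hence $\alpha\cdot C>0$, and $\alpha$ is K\"ahler. For any decomposition
$\alpha=P+N$ we have
$$
R_C\cdot P\geq\sqrt{P^2}\geq V^{-1/2}P^2 .
$$
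So there is no $\delta$-active curve when $1+\delta<V^{-1/2}$, and
Theorem~\ref{thm:sharp} applies.
\end{proof}

\subsection{Blow-ups of equal size}
We use Nagata's inequality in the following form \cite{OA}: a plane curve
of degree $d$ with multiplicities $m_1,\dots,m_l$ at $l\geq10$ very general
points satisfies
\begin{equation}\label{eq:nagata}
m_1+\dots+m_l<d\sqrt l .
\end{equation}

\begin{lemma}\label{lem:degree}
Let $C$ be a negative curve which is not a $(-1)$-curve. In its standard
presentation, put $x=\frac1d\sum m_i$. Then $3<x<\sqrt n$ and
$\lambda_Cd\geq2x$.
\end{lemma}

\begin{proof}
The bounds on $x$ follow from $K\cdot C>0$ and \eqref{eq:nagata}. Put
$m=\sum m_i\geq10$. We must show that $\lambda_Cd^2\geq2m$.

In case (1) of Lemma~\ref{lem:negative}, we have
$d^2=\sum m_i^2+C^2\geq\mu(m-1)$. Hence
$\lambda_Cd^2\geq\frac52(m-1)\geq2m$.

In case (2), we have $\lambda_C=1$ and
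$$
d^2-2m=\sum_{i<n}m_i(m_i-2)-2,
$$
where $m_i\geq2$ for $i<n$. This is positive unless all these $m_i$ are
equal to $2$. In that case $d=2\sqrt{n-1}$. If $n>10$, this contradicts
\eqref{eq:nagata} for the first $n-1$ points. If $n=10$, it gives $g=1$,
which is excluded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equal}]
Put $\rho=\sqrt r$ and $\eta=H-\frac1\rho\sum E_i$. The class $\eta$ is
dominant, and it is nef by \eqref{eq:nagata}. We have
$$
\eta^2=0,\qquad\eta\cdot H=1,\qquad K\cdot\eta=\rho-3 .
$$
A class as in the theorem can be written $tH+u\eta$ with $t,u>0$, and it is
K\"ahler. It is normalized when $u(\rho-3-2t)=t(3+t)$. So we have to treat
the classes
$$
\alpha_t=tH+u(t)\eta,\qquad u(t)=\frac{t(3+t)}{\rho-3-2t},\qquad
0<t<\frac{\rho-3}2 .
$$
We claim that for every such $t$, and every negative curve $C$ with
$K\cdot C>0$,
\begin{equation}\label{eq:claim}
R_C\cdot\eta\leq2t\quad\Longrightarrow\quad K\cdot C\leq\alpha_t\cdot C .
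\end{equation}

Let us first deduce the theorem. Suppose that $C$ is $\delta$-active for
$\alpha_t$, with a decomposition $\alpha_t=P+N$. By \eqref{eq:hodge},
$$
R_C\cdot\eta\leq2(1+\delta)\,P\cdot\eta
\leq2(1+\delta)\,\alpha_t\cdot\eta=2(1+\delta)t .
$$
For small $\delta$ the claim applies to $t'=(1+\delta)t$, and gives
$K\cdot C\leq\alpha_{t'}\cdot C$. Given $\eps>0$, choose $\delta$ so small that
$t'\leq(1+\eps)t$ and $u(t')\leq(1+\eps)u(t)$. As $H$ and $\eta$ are nef, we
get $K\cdot C\leq(1+\eps)\alpha_t\cdot C$, and Theorem~\ref{thm:sharp} applies.

We now prove \eqref{eq:claim}. Let $C^0$ and $R^0$ be the classes whose
coordinates in the basis $(H,E_i)$ are those of $C$ and $R_C$ in the
standard presentation of $C$. They are dominant, and so are $\eta$ and
$\alpha_t$. By \eqref{eq:dom},
$$
R_C\cdot\eta\geq R^0\cdot\eta,\qquad
\alpha_t\cdot C\geq\alpha_t\cdot C^0 .
$$
With $x$ as in Lemma~\ref{lem:degree}, write $x=\rho(1-y)$, where $0<y<1$.
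That lemma gives
$$
2t\geq R^0\cdot\eta=\lambda_Cd\,y-3+\frac n\rho
\geq2xy-3+\frac{x^2}\rho=x(1+y)-3 .
$$
Since $x(1+y)=\rho(1-y^2)$, we deduce three inequalities:
$$
\rho-3-2t\leq\rho y^2,\qquad
3+t\geq\frac{\rho(1-y^2)}2,\qquad
t\geq\frac{(x-3)(1+y)}2 .
$$
The first two give $u(t)\,y\geq t(1-y^2)/2y$. Using the third,
$$
\frac{\alpha_t\cdot C^0}{d}=t+u(t)\,y
\geq(x-3)\,\frac{(1+y)(1+2y-y^2)}{4y}.
$$
The last fraction is at least $1$, because
$$
(1+y)(1+2y-y^2)-4y=(1-y)(1+y^2)\geq0 .
$$
As $K\cdot C=(x-3)d$, this proves \eqref{eq:claim}.
\end{proof}

\end{document}
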